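\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\let\Im\relax
\let\Re\relax
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Hion}{H^{\rm ion}}
\newcommand{\VO}{V_{\mathcal O}}
\newcommand{\VP}{V_{\mathcal P}}

\begin{document}

\title{Rydberg series, ionization thresholds and finite-size effects in the response of many-electron molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}
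\maketitle

\begin{abstract}
We consider the linear response of an atom or molecule with $N$ interacting electrons and Coulomb forces, at every energy from the single-ionization threshold up to the double-ionization threshold. We prove that the resolvent, in the whole space or in a large ball, is given to leading order by one formula, built from the scattering matrix and an explicit return amplitude. In the whole space this is the formula of multichannel quantum defect theory. It yields Rydberg's formula for the excited states, an exact count of the states in each high shell, the $n^{-3}$ law for line intensities, and the continuity of the mean absorption across each threshold. In a ball of radius $L$ it gives the finite-size error itself, and shows that the critical smoothing at the first threshold is of order $L^{-3/2}$.
\end{abstract}
\tableofcontents

\section{Introduction}

Shine weak light of frequency $\omega$ on a molecule in its ground state. The absorption spectrum, encoded in the response function $\widehat K(\omega)$, has a characteristic shape. Infinitely many lines accumulate at the ionization energy. A continuum then starts with a jump, and new series of resonances accumulate below each excited level of the ion. A computation in a region of size $L$ replaces all of this by finitely many lines, which are then broadened by a parameter $\eta$. This paper determines, for the full many-electron Schrödinger equation, the structure of the spectrum at the thresholds and what the truncation does to it.

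Let $H$ be the Hamiltonian of $N$ electrons, $(E_0,\psi_0)$ a ground state, and $R(z)=(H-z)^{-1}$. For a perturbation $\VP$ and an observable $\VO$, the response function is given by Kubo's formula
\begin{equation}\label{eq:K}
\widehat K(z)=-\jp{\VO\psi_0,R(E_0+z)\VP\psi_0}-\jp{\VP\psi_0,R(E_0-z)\VO\psi_0},\qquad \Im z>0 .
\end{equation}
An electron that leaves the molecule sees the attractive potential $-q/|x|$ of the ion. It can be sent back, either by this potential or by the wall of the box, with a complex amplitude $w$. It is then scattered by the ion, with a matrix $S$, and leaves again. Summing over the returns suggests that
\begin{equation}\label{eq:heur}
R_L(z)\approx R_++2\pi i\,D^*\big(Sw+(Sw)^2+\cdots\big)D ,
\end{equation}
where $R_L$ is the resolvent in the box, $R_+$ is the outgoing resolvent, and $D$ maps a source to the wave it emits. Our main result is that \eqref{eq:heur} is asymptotically exact. It holds for any number of electrons and nuclei, with no assumption of symmetry, non-degeneracy or genericity.

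For $L=\infty$, formula \eqref{eq:heur} is the content of quantum defect theory, developed by Seaton and others \cite{Seaton} to explain Rydberg's empirical formula for spectral series. The threshold laws that go with it are due to Wigner \cite{Wigner} and Gailitis \cite{Gailitis}; see also \cite{FanoCooper}. Those derivations reduce the problem to finitely many radial equations. Relations between levels in a box and scattering data are similarly used in physics \cite{Luscher,MRT}, and \cite{BBH} is a recent study of finite-volume effects on smoothed spectra.

On the mathematical side, the many-body resolvent is well understood away from thresholds \cite{BalslevCombes,PSS}. The number of bound states is infinite \cite{Zhislin}, and Weyl-type asymptotics are available for their counting function \cite{Ivrii}. For one particle in an attractive long-range potential, the threshold has been studied in \cite{Yafaev,BGS,FournaisSkibsted,DerezinskiSkibsted,Sussman}. The closest work to ours is that of Skibsted and Wang \cite{SkibstedWang}. Among other results, they obtain the limit of the many-body resolvent at a two-cluster threshold approached from the side of the continuum, which is the case $w=0$ of \eqref{eq:heur}. Finite-size errors on $\widehat K$ were estimated by Dupuy and Levitt \cite{DupuyLevitt} for one electron in a short-range potential, strictly above the threshold and for $\eta L$ large. They left open both Coulomb tails and interacting electrons. Later work treats higher-order smoothing \cite{CHT} and mean-field models \cite{DuchelLevitt,DLL}. To our knowledge, neither Rydberg's formula with its quantum defects nor the finite-size law \eqref{eq:heur} had been derived from the many-electron Schrödinger equation.

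\section{Notations and assumptions}

Let $\mathfrak h=L^2(\R^3;\C^2)$ and $\cH=\bigwedge^N\mathfrak h$, with $N\ge1$. Given nuclei of charges $Z_j>0$ at positions $R_j$, we set
\[
H=\sum_{i=1}^N\Big(-\Delta_{x_i}-\sum_j\frac{Z_j}{|x_i-R_j|}\Big)+\sum_{i<i'}\frac1{|x_i-x_{i'}|}
\]
on $\cH$. The same operator with $N-1$ electrons is $\Hion$.

\begin{assumption}[Neutral or positive system]
The charge of the ion, $q=\sum_jZ_j-(N-1)$, is positive.
\end{assumption}

Let $\Sigma_1=\inf\sigma(\Hion)$ and $\Sigma_2=\inf\sigma_{\rm ess}(\Hion)$ be the single- and double-ionization thresholds. If $N=1$, then $\Hion=0$ on $\C$ and $\Sigma_2=+\infty$. By the HVZ and Zhislin theorems, $\sigma_{\rm ess}(H)=[\Sigma_1,\infty)$ and $E_0=\inf\sigma(H)<\Sigma_1<\Sigma_2$. Eigenfunctions below the essential spectrum decay exponentially, together with their gradients \cite{RS4}. By a \emph{threshold} we mean an eigenvalue of $\Hion$ below $\Sigma_2$.

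\begin{assumption}[Observable and perturbation]
$\VO$ and $\VP$ are of the form $\sum_iv(x_i)$, with $v$ real, measurable and polynomially bounded.
\end{assumption}

This includes the dipole operator. We write $\phi_{\mathcal O}=\VO\psi_0$ and $\phi_{\mathcal P}=\VP\psi_0$.

For $L\in(0,\infty]$, let $H_L$ be the operator $H$ with every electron confined to the ball $B_L$ by Dirichlet conditions, so that $H_\infty=H$. Its resolvent $R_L(z)=(H_L-z)^{-1}$ is extended by zero to $\cH$. The statement $L\to\infty$ always allows $L=\infty$. If $E_0$ has multiplicity $d$, let $\psi_{0,L}$ be the normalized projection of $\psi_0$ on the $d$ lowest eigenvectors of $H_L$, and let $E_{0,L}=\inf\sigma(H_L)$. We define $\widehat K_L$ by \eqref{eq:K} with $R_L,\psi_{0,L},E_{0,L}$.

We denote by $L^2_a$ and $H^1_a$ the spaces with weight $\jp{\cdot}^a$, where $\jp x=(1+|x|^2)^{1/2}$. The variable is $x\in\R^3$ or $X=(x_1,\dots,x_N)$. Adjoints are taken for the $L^2$ pairing, and square roots are principal.

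\section{Main results}

\subsection{The resolvent near the real axis}
For $\Im\zeta>0$, define the effective quantum number $\nu(\zeta)=q/(2\sqrt{-\zeta})$ and the \emph{return amplitude}
\begin{equation}\label{eq:w}
w(\zeta,L)=\begin{cases}-i\exp\Big(2i\displaystyle\int_0^L\sqrt{\zeta+q/r}\,dr\Big)&\text{if }\Re\zeta\ge-q/L,\\[6pt]
\exp\big(2\pi i\,\nu(\zeta)\big)&\text{if }\Re\zeta<-q/L .\end{cases}
\end{equation}
In the first case an electron of energy $\zeta$ reaches the wall, and $w=0$ if $L=\infty$. In the second case the Coulomb attraction turns it back first. Given $\delta>0$, we call $(\zeta,L)$ \emph{$\delta$-admissible} if
\[
|w(\zeta,L)|\le1-\delta,\qquad\text{and either }L=\infty\text{ or }|1+L\Re\zeta/q|\ge\delta .
\]
The first condition says that $\Im\zeta$ is at least a small fraction of the level spacing. The second keeps the classical turning point away from the wall.

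Fix $E\in[\Sigma_1,\Sigma_2)$. Let $\Phi_1,\dots,\Phi_p$ be an orthonormal basis of the eigenvectors of $\Hion$ with eigenvalues $e_\alpha\le E$. The space of asymptotic amplitudes is $\mathfrak a=L^2(S^2;\C^2)^p$. Let $\mathbf w=\mathbf w(z,L)$ act on its $\alpha$-th component as multiplication by $w(z-e_\alpha,L)$. Let $P$ be the projection on $\ker(H-E)$.

\begin{theorem}\label{thm:main}
For every $E\in[\Sigma_1,\Sigma_2)$, the projection $P$ has finite rank, and there are a unitary operator $S$ on $\mathfrak a$, a compact operator $D:L^2_1\to\mathfrak a$ and a bounded operator $R_+:L^2_1\to L^2_{-1}$, with $\Im R_+=\pi D^*D$, such that the following holds. For every $\delta>0$, as $z\to E$ and $L\to\infty$ with all the pairs $(z-e_\alpha,L)$ $\delta$-admissible,
\begin{equation}\label{eq:main}
R_L(z)=\frac P{E-z}+R_++2\pi i\,D^*S\mathbf w(1-S\mathbf w)^{-1}D+o(1)
\end{equation}
in the norm of operators from $L^2_1$ to $L^2_{-1}$.
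\end{theorem}

The proof is in Section \ref{sec:proof}. We also show there that $S$ is the electron--ion scattering matrix: it maps the incoming amplitudes of generalized eigenfunctions to their outgoing amplitudes. The theorems below are derived from this proof in Section \ref{sec:conseq}.

\subsection{Rydberg series}
Write the eigenvalues of $H$ below $\Sigma_1$ as $\Sigma_1-q^2/(4\nu^2)$ with $\nu>0$, and count them with multiplicity. Let $g=\dim\ker(\Hion-\Sigma_1)$, spin included.

\begin{theorem}\label{thm:rydberg}
At $E=\Sigma_1$, the operator $S-1$ is compact. Let $(b_j)$ be an orthonormal eigenbasis of $S$, with eigenvalues $e^{2\pi i\mu_j}$, $\mu_j\in[0,1)$. Let $c$ and $c_1<c_2$ be numbers in $(0,1)$ different from all the $\mu_j$. Then, for all large integers $n$:
\begin{enumerate}
\item $H$ has exactly $2gn^2$ eigenvalues with $n-c<\nu<n+1-c$;
\item the number of eigenvalues with $c_1<n-\nu<c_2$ equals the number of $j$ with $c_1<\mu_j<c_2$.
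\end{enumerate}
Moreover, $S$ is the strong limit of the scattering matrices at energy $E$ as $E\downarrow\Sigma_1$.
\end{theorem}

Each \emph{quantum defect} $\mu_j\neq0$ therefore produces a series of eigenvalues
\[
\Sigma_1-\frac{q^2}{4(n-\mu_j)^2}+o(n^{-3}),
\]
which is Rydberg's formula. All the other states of the $n$-th shell have $\nu$ close to $n$. The last assertion is Seaton's relation between quantum defects and zero-energy phase shifts.

\subsection{Threshold laws}
Let $m_\phi$ be the spectral measure of $H$ for the vector $\phi$. For $\phi=\phi_{\mathcal P}$, this is the absorption spectrum.

\begin{theorem}\label{thm:laws}
Let $E$ be any threshold and $\phi\in L^2_1$.
\begin{enumerate}
\item On some interval $(E,E+\varepsilon)$, $m_\phi$ has a continuous density, which tends to $\|D\phi\|^2$ at $E$.
\item Let $\lambda_n=E-q^2/(4n^2)$ and $\Delta_n=q^2/(2n^3)$. The measures $I\mapsto\Delta_n^{-1}m_\phi(\lambda_n+\Delta_nI)$ converge vaguely on $\R$ to a $1$-periodic measure, whose mass per period is $\|D\phi\|^2$.
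\item If $E=\Sigma_1$, this periodic measure is $\sum_{k\in\Z}\sum_j|\jp{b_j,D\phi}|^2\,\delta_{k-\mu_j}$.
\end{enumerate}
\end{theorem}

Item (1) is Wigner's law; in substance it is contained in \cite{SkibstedWang}. Item (2) says that the lines or resonances below a threshold repeat with an asymptotically fixed profile, and that their mean is the absorption just above the threshold, as predicted in \cite{Gailitis,FanoCooper}. Item (3) gives the line intensities, which are of order $n^{-3}$.

\subsection{Truncation in space}
\begin{theorem}\label{thm:box}
Let $E\in[\Sigma_1,\Sigma_2)$ not be an eigenvalue of $H$, and let $\omega=E-E_0$. Then $\widehat K(\omega)=\lim_{\eta\downarrow0}\widehat K(\omega+i\eta)$ exists. As $z\to\omega$ and $L\to\infty$, with the pairs $(E_0+z-e_\alpha,L)$ $\delta$-admissible and $\mathbf w=\mathbf w(E_0+z,L)$,
\begin{equation}\label{eq:box}
\widehat K_L(z)-\widehat K(\omega)=-2\pi i\,\jp{D\phi_{\mathcal O},S\mathbf w(1-S\mathbf w)^{-1}D\phi_{\mathcal P}}+o(1).
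\end{equation}
In particular, $\widehat K_L(\omega+i\eta)\to\widehat K(\omega)$ if $\eta\to0$ and $\eta L\to\infty$. At $E=\Sigma_1$ it suffices that $\eta\to0$ and $\eta L^{3/2}\to\infty$, and this exponent is sharp. Indeed, if $\VO=\VP$ and $\eta=\gamma L^{-3/2}$ with $\gamma>0$, then
\begin{equation}\label{eq:crit}
\widehat K_L(\omega+i\eta)-\widehat K(\omega)=-2\pi i\sum_j|\jp{b_j,D\phi_{\mathcal P}}|^2\frac{e^{2\pi i\mu_j}w_L}{1-e^{2\pi i\mu_j}w_L}+o(1),\qquad w_L=-ie^{4i\sqrt{qL}-\frac{2\gamma}{3\sqrt q}},
\end{equation}
which has no limit as $L\to\infty$ unless $\Im\widehat K(\omega)=0$.
\end{theorem}

If $E$ is an eigenvalue, the same formulas hold after subtracting the pole $\jp{\phi_{\mathcal O},P\phi_{\mathcal P}}/(z-\omega)$ from $\widehat K$ and $\widehat K_L$.

\subsection{Remarks}

\subsubsection{Averaging over the radius.} The right-hand side of \eqref{eq:crit} is holomorphic in $w_L$ and vanishes at $w_L=0$. Averaging $\widehat K_L$ as $\sqrt L$ runs over an interval of length $\pi/(2\sqrt q)$ therefore recovers $\widehat K(\omega)$ in the limit, however small $\gamma$ is. This justifies, at the threshold, a smoothed form of the stabilization method \cite{MRT}.

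\subsubsection{Polar ions.} We do not assume that the ion has zero dipole moment. Dipole couplings decay like $|x|^{-2}$. Near a threshold the electron moves at speed of order $|x|^{-1/2}$, so any decay faster than $|x|^{-3/2}$ is of short range.

\subsubsection{Limitations.} We obtain no rate for the remainder in \eqref{eq:main}. We do not treat energies above $\Sigma_2$, the case $q\le0$, or mean-field models. The explicit form of $w$ is specific to a ball.

\section{An explicit illustration}
For hydrogen ($N=1$, one nucleus at the origin), Theorem \ref{thm:main} reduces to Proposition \ref{prop:coulomb} below, and $S=1$ at threshold. Take $\VO=\VP=x_3$. The vector $\phi=x_3\psi_0$ is a $p$-wave with reduced radial part $\frac2{\sqrt3}(q/2)^{3/2}r^2e^{-qr/2}$, and
\[
\|D\phi\|^2=\frac43\Big(\frac q2\Big)^3\Big(\int_0^\infty r^{5/2}e^{-qr/2}J_3(2\sqrt{qr})\,dr\Big)^2=\frac{2^{11}}{3e^4q^4}.
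\]
Theorem \ref{thm:laws} then gives the intensity $\Delta_n\|D\phi\|^2=2^{10}/(3e^4q^2n^3)$ for the $n$-th Lyman line, to leading order. This agrees with the classical exact value $\frac4{q^2}\cdot\frac{2^8n^7(n-1)^{2n-5}}{3(n+1)^{2n+5}}$.

\section{The Coulomb resolvent near the real axis}\label{sec:coulomb}

Let $h_L=-\Delta-q/|x|$ on $B_L$ with Dirichlet conditions, $h=h_\infty$, and $G_L(\zeta)=(h_L-\zeta)^{-1}$, extended by zero. In the partial wave $l$, after multiplication by $r$, the homogeneous equation is
\begin{equation}\label{eq:radial}
u''+\Big(\zeta+\frac qr-\frac{l(l+1)}{r^2}\Big)u=0 .
\end{equation}
We use the Liouville transformation $k=\sqrt{\zeta+q/r}$, $\xi=\int_0^rk$, $u=k^{-1/2}v$. It turns \eqref{eq:radial} into $v_{\xi\xi}+v=Uv$, with
\begin{equation}\label{eq:U}
U=\frac{l(l+1)}{qr(1+t)}+\frac{3+8t}{16qr(1+t)^3},\qquad t=\frac{\zeta r}q .
\end{equation}
Suppose that $\Im\zeta\ge0$ and $\Re\zeta\ge-(1-\delta)q/L$. Then $|k|^2\ge c_\delta(|\zeta|+q/r)$ on $(0,L]$, so that $|Uk|\le C_{l,\delta}\,r^{-3/2}$. Also, $\Im\xi$ is nondecreasing. Hence for bounded $y_0$ the Volterra equation
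\begin{equation}\label{eq:volterra}
y(r)=y_0(r)+\int_r^L\frac{e^{2i(\xi(r')-\xi(r))}-1}{2i}\,(Uky)(r')\,dr'
\end{equation}
is solved by its Neumann series, with a kernel bounded by $Cr'^{-3/2}$. If $y_0$ is a combination of $1$ and $e^{-2i\xi}$, then $k^{-1/2}e^{i(\xi-\pi/4)}y$ solves \eqref{eq:radial}.

For $\zeta=\lambda\ge0$ and $L=\infty$, this gives solutions $u_l^\pm$, continuous in $\lambda\ge0$, with $u^-_l=\overline{u^+_l}$ and
\[
u_l^\pm\sim k^{-1/2}e^{\pm i(\xi-\pi/4)},\qquad (u_l^\pm)'\sim\pm ik\,u_l^\pm\qquad(r\to\infty).
\]
The solution that is regular at the origin is proportional to a real one, so we can normalize it as
\[
\varphi_l=u_l^--c_lu_l^+,\qquad|c_l|=1,\qquad\overline{\varphi_l}=-\overline{c_l}\,\varphi_l .
\]
At $\lambda=0$ it is a multiple of $\sqrt r\,J_{2l+1}(2\sqrt{qr})$, which behaves like a multiple of $r^{1/4}\sin(\xi-\pi/4)$. Thus
\begin{equation}\label{eq:c0}
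c_l=1\quad\text{for all }l\text{ when }\lambda=0 .
\end{equation}
We define three operators by their action on the partial wave $l$:
\begin{itemize}
\item $C(\lambda)$, acting on $L^2(S^2;\C^2)$, is multiplication by $c_l$;
\item $\cF(\lambda)$, with values in $L^2(S^2;\C^2)$, is $f\mapsto(4\pi)^{-1/2}\int_0^\infty\overline{\varphi_l}f\,dr$;
\item $G_+(\lambda)$ has kernel $\frac i2\varphi_l(r_<)u_l^+(r_>)$.
\end{itemize}
A direct computation gives $\Im G_+=\pi\cF^*\cF$.

\begin{proposition}\label{prop:coulomb}
Let $s>3/4$ and $\lambda\ge0$. Along any sequence of $\delta$-admissible pairs with $\zeta\to\lambda$, $L\to\infty$ and $w(\zeta,L)\to w$,
\[
G_L(\zeta)\to G_+(\lambda)+2\pi i\,\cF^*\,Cw(1-Cw)^{-1}\cF
\]
in the norm of operators from $L^2_s$ to $L^2_{-s}$. Moreover, $\cF:L^2_s\to L^2(S^2;\C^2)$ is compact, and $G_+$ is norm continuous in $\lambda\ge0$.
\end{proposition}

\begin{proof}
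By Lemma \ref{lem:uniform}, applied with an exponent in $(3/4,s)$, and Lemma \ref{lem:compact}, it suffices to prove convergence in each partial wave, against functions compactly supported in $(0,\infty)$.

Let $\theta_l$ solve \eqref{eq:radial} and vanish at $L$, or decay if $L=\infty$. We claim that, suitably normalized, $\theta_l\to u_l^+-wu_l^-$ locally uniformly. Given the claim, write $u_l^+-wu_l^-=(1-wc_l)u_l^+-w\varphi_l$. The Wronskian of $u_l^-$ and $u_l^+$ is $2i$, and the regular solution is continuous in $\zeta$. Hence the Green function converges to
\[
\frac i2\varphi_l(r_<)u_l^+(r_>)+\frac i2\,\frac{wc_l}{1-wc_l}\,\varphi_l(r)\overline{\varphi_l(r')},
\]
which is the desired limit. Passing to subsequences, there are three cases.

\emph{Case 1: $\Re\zeta\ge-q/L$.} The solution $\theta_l$ corresponds to $y_0=1-e^{2i(\xi(L)-\xi(r))}=1-iw(\zeta,L)e^{-2i\xi(r)}$ in \eqref{eq:volterra}. This function is bounded by $2$, and the claim follows by dominated convergence in the Neumann series.

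\emph{Case 2: $L=\infty$ and $\Re\zeta<0$.} Here $\lambda=0$. Put $\kappa=\sqrt{-\zeta}$, so that $2\kappa\nu=q$. We take the Whittaker function $\theta_0=\Gamma(1-\nu)W_{\nu,1/2}(2\kappa r)$. By \cite[13.2.9]{DLMF},
\[
\theta_0=1-\kappa r-qr\big(\log(2\kappa r)+\psi(1-\nu)+2\gamma_E-1\big)+o(r)\qquad(r\to0),
\]
where $\psi$ is the digamma function and $\gamma_E$ is Euler's constant. Since $\nu\to\infty$ with $|\arg\nu|\le\pi/4$, the reflection formula gives $\psi(1-\nu)=\log\nu+\pi\cot\pi\nu+o(1)$. Let $\tau=\lim\cot\pi\nu=-i(1+w)/(1-w)$. Solutions depend continuously on $\zeta$ and on the coefficients of $1$ and $r$ in this expansion. Comparing with the expansions of the Bessel functions, we find
\[
\theta_0\to-\pi\sqrt{qr}\,(Y_1+\tau J_1)(2\sqrt{qr}) .
\]
At infinity this behaves like a multiple of $r^{1/4}\big(\tau\sin(\xi-\frac\pi4)-\cos(\xi-\frac\pi4)\big)$. It is therefore a nonzero multiple of $u_0^+-wu_0^-$.

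To raise $l$ we use the ladder operator $A_l=\partial_r-\frac{l+1}r+\frac q{2(l+1)}$ \cite{InfeldHull}. It maps solutions of \eqref{eq:radial} with index $l$ to solutions with index $l+1$, and it preserves exponential decay. At $\lambda=0$ we have $k\to0$ at infinity, so $A_lu_l^\pm=\frac q{2(l+1)}u_{l+1}^\pm$. The claim follows by induction.

\emph{Case 3: $L<\infty$ and $\Re\zeta\le-(1+\delta)q/L$.} We compare directly with Case 2. Let $u=G_\infty(\zeta)f$ with $f$ compactly supported, and $L_1=L/(1+\delta/2)$. For $|x|\ge L_1$ we have $-q/|x|-\Re\zeta\ge\delta q/(2L)$. By Lemma \ref{lem:uniform}, $\Im\zeta\ge cL^{-3/2}$. Agmon's estimate with the weight $\exp\big(c'L^{-1/2}\min((|x|-L_1)_+,L)\big)$, $c'$ small, then shows that $u=O(e^{-c''\sqrt L})$ in $H^1(|x|>(L_1+L)/2)$. Cutting off $u$ in that region gives $\|G_L(\zeta)f-u\|\to0$.

Finally, take $L=\infty$ and $\Re\zeta\ge0$, so that $w=0$. We obtain that $G_+$ is compact, hence so is $\cF$. Continuity in $\lambda$ follows by a diagonal argument.
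\end{proof}

\section{Reduction to the ionization channels}\label{sec:reduction}

We use a variant of the Feshbach reduction (compare \cite{SkibstedWang}). Instead of projecting the channels out, we raise them in energy. This takes care of antisymmetry and of the box at the same time.

Fix $E\in[\Sigma_1,\Sigma_2)$. With $\mathcal A$ the antisymmetrizing projection, define
\[
J_0:\mathfrak h^p\to\cH,\qquad J_0f=\sqrt N\,\mathcal A\sum_\alpha f_\alpha\otimes\Phi_\alpha .
\]
On $\cH$ we have $J_0J_0^*=\sum_i\Pi_i$, where $\Pi_i$ projects on the span of the $\Phi_\alpha$ in the variables other than the $i$-th.

\begin{lemma}\label{lem:hvz}
There are $\beta,\delta_0>0$ and smooth compactly supported $\Xi_1,\dots,\Xi_m\in\cH$ such that
\[
H+\beta J_0J_0^*+\beta\sum_k|\Xi_k\rangle\langle\Xi_k|\ge E+3\delta_0,\qquad\Sigma_1-q^2/4+\beta\ge E+3\delta_0 .
\]
\end{lemma}

\begin{proof}
Choose $E'>E$ such that $(E,E')$ does not meet $\sigma(\Hion)$, and $\beta\ge E'-\Sigma_1+q^2/4$. Take a partition $\sum_{i=0}^Nj_i^2=1$ with $|\nabla j_i|\le C/\varrho$ and $j_0$ compactly supported. For $i\ge1$, we require $j_i$ to be supported in $|x_i|\ge\varrho$ and symmetric in the other variables.

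Since the $\Phi_\alpha$ decay, $[\Pi_i,j_i]=O(1/\varrho)$. For normalized $\Psi\in\cH$ this gives $\|\Pi_i\Psi\|^2\ge\|\Pi_ij_i\Psi\|^2-C/\varrho$. Dropping the kinetic energy and the repulsion of electron $i$, we get
\[
\jp{j_i\Psi,Hj_i\Psi}+\beta\|\Pi_i\Psi\|^2\ge\jp{j_i\Psi,(\Hion+\beta\Pi_i)j_i\Psi}-C/\varrho\ge E'\|j_i\Psi\|^2-C/\varrho .
\]
By the IMS formula, $H+\beta J_0J_0^*\ge E'-C/\varrho-Cj_0^2$. As $j_0^2$ is relatively compact and $\varrho$ is arbitrary, the essential spectrum of $H+\beta J_0J_0^*$ lies in $[E',\infty)$. There are thus finitely many eigenvalues below $(E+E')/2$. We take for the $\Xi_k$ good approximations of large multiples of the corresponding eigenvectors.
\end{proof}

On $\mathcal K=\mathfrak h^p\oplus\C^m$, put
\[
J(f,c)=J_0f+\sum_kc_k\Xi_k,\qquad h_L^{\rm c}=\bigoplus_\alpha(e_\alpha+h_L)\oplus(E+1).
\]
Let $\chi_L$ denote a smooth radial cutoff in all the variables, equal to $1$ for $|X|\le L/2$ and to $0$ for $|X|\ge3L/4$. For $L<\infty$, define $J_L$ like $J$, with $f_\alpha$ restricted to $B_L$ and $\Phi_\alpha$ replaced by $\chi_L\Phi_\alpha$. Put $J_\infty=J$. The operators $J_L$ and $J_L^*$ are uniformly bounded on every $L^2_a$, and $J_L^*$ is also uniformly bounded from $H^1_a$ to $H^1_a$ on functions that vanish outside the box.

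For $\Psi$ supported in the box, $\|(J_L^*-J^*)\Psi\|\le Ce^{-cL}\|\Psi\|$. Hence $\widetilde H_L=H_L+\beta J_LJ_L^*\ge E+2\delta_0$ for large $L$. For $|z-E|<\delta_0$ we define
\begin{gather*}
\widetilde R_L=(\widetilde H_L-z)^{-1},\qquad\widetilde r_L=(h_L^{\rm c}+\beta-z)^{-1},\\
T_L=\sqrt\beta\,J_L^*\widetilde R_L,\qquad Y_L=\beta\big(J_L^*\widetilde R_LJ_L-\widetilde r_L\big).
\end{gather*}
These are holomorphic in $z$, and $Y_L(z)^*=Y_L(\bar z)$. From now on $s=7/8$.

\begin{lemma}\label{lem:Y}
For every $a\in\R$, $\widetilde R_L$ and $\widetilde r_L$ are bounded from $L^2_a$ to $H^1_a$, and $Y_L$ is bounded from $L^2_a$ to $H^1_{a+2}$, uniformly in $z$ and large $L$. As $z\to E$ and $L\to\infty$, the operators
\[
\widetilde R_L:L^2_1\to L^2_{-1},\qquad T_L:L^2_1\to L^2_s,\qquad Y_L:L^2_{-s}\to L^2_s
\]
converge in norm to their values $\widetilde R,T,Y$ at $(z,L)=(E,\infty)$. These limits are compact.
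\end{lemma}

\begin{proof}
Conjugation by $\jp{\varepsilon X}^a$ changes the form of $\widetilde H_L$ by $O(\varepsilon)$ in $H^1$ norm. For the nonlocal part this uses the decay of the $\Phi_\alpha$. Coercivity then gives the bound on $\widetilde R_L$, and the same argument applies to $\widetilde r_L$.

Let $B_L'=H_LJ_L-J_Lh_L^{\rm c}$. On the component $\alpha$,
\[
B'_Lf=\sqrt N\,\mathcal A\big(I\,f\otimes\chi_L\Phi_\alpha+f\otimes[-\Delta,\chi_L]\Phi_\alpha\big),
\]
where, by the definition of $q$,
\[
I=\sum_jZ_j\Big(\frac1{|x_1|}-\frac1{|x_1-R_j|}\Big)+\sum_{i\ge2}\Big(\frac1{|x_1-x_i|}-\frac1{|x_1|}\Big).
\]
We have
\[
\Big|\frac1{|x-y|}-\frac1{|x|}\Big|\le\frac{|y|}{|x|^2}\Big(1+\frac{|y|}{|x-y|}\Big),
\]
which we use for $|x|\ge1$. By Hardy's inequality in $x_1$ and the decay of $\Phi_\alpha$, the first term of $B'_L$ is bounded from $H^1_a$ to $L^2_{a+2}$. So is the second, because it is $O(e^{-cL})$ and $|x_1|\le L$.

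On functions supported in $B_L$, the operator $J_L^*J_L-1$ is the sum of three terms: a matrix of size $O(e^{-cL})$, the exchange operator, and a finite-rank operator coming from the $\Xi_k$. The last two have exponentially decaying $H^1$ kernels. Hence $J_L^*J_L-1$ is uniformly bounded from $H^1_a$ to $H^1_{a+2}$.

Now $\widetilde H_LJ_L=J_L(h^{\rm c}_L+\beta)+\widetilde B_L$, with $\widetilde B_L=B'_L+\beta J_L(J_L^*J_L-1)$. Therefore
\[
Y_L=\beta(J_L^*J_L-1)\widetilde r_L-\beta J_L^*\widetilde R_L\widetilde B_L\widetilde r_L,
\]
which gives the bound on $Y_L$.

The form domains of the $H_L$ increase to a dense subspace of that of $H$, and the forms are uniformly coercive. So $\widetilde R_L$, $\widetilde r_L$, $T_L$ and $Y_L$ converge strongly on $L^2$. Since $s<1$, Lemma \ref{lem:compact} upgrades this to the stated norm convergence.
\end{proof}

Define
\[
M_L=1-\beta J_L^*\widetilde R_LJ_L,\qquad\cG_L=(1-\beta\widetilde r_L)^{-1}=1+\beta(h^{\rm c}_L-z)^{-1}.
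\]
Then $\cG_LM_L=1-\cG_LY_L$. Since $H_L=\widetilde H_L-\beta J_LJ_L^*$, the resolvent identity gives, for $\Im z\ne0$,
\begin{equation}\label{eq:krein}
M_L^{-1}=1+\beta J_L^*R_LJ_L,\qquad R_L(z)=\widetilde R_L(z)+T_L(\bar z)^*M_L(z)^{-1}T_L(z).
\end{equation}
For real $z$, the map $u\mapsto\widetilde R_LJ_Lu$ is a bijection from $\ker M_L(z)$ onto $\ker(H_L-z)$, with inverse $\beta J_L^*$. We drop the index $L$ when $L=\infty$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We may restrict to a sequence along which $\mathbf w$ converges, and we call the limit $\mathbf w$ again. Thus $\|\mathbf w\|\le1-\delta$. Put
\[
F=\sqrt\beta\bigoplus_\alpha\cF(E-e_\alpha),\qquad C=\bigoplus_\alpha C(E-e_\alpha),\qquad\cG_+=1+\beta\Big(\bigoplus_\alpha G_+(E-e_\alpha)\oplus1\Big),
\]
with $F=0$ on $\C^m$. Then $\Im\cG_+=\pi F^*F$, and $C$ commutes with $\mathbf w$. By Proposition \ref{prop:coulomb},
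\begin{equation}\label{eq:Gw}
\cG_L(z)\to\cG_{\mathbf w}=\cG_++2\pi i\,F^*QF,\qquad Q=C\mathbf w(1-C\mathbf w)^{-1},
\end{equation}
in norm from $L^2_s$ to $L^2_{-s}$. In Steps 1 and 2 we assume that $P=0$.

\subsection*{Step 1: the operator $1-\cG_+Y$ is invertible on $L^2_{-s}$}
We follow the scheme of \cite{Agmon}. As $Y$ is compact, it suffices to prove injectivity. Let $u=\cG_+Yu$ and $f=Yu$. Since $Y$ is symmetric,
\[
0=\Im\jp{f,u}=\pi\|Ff\|^2 .
\]
Write $u=f+\beta v$. The channel components of $v$ are $G_+(E-e_\alpha)f_\alpha$, with $\cF f_\alpha=0$. We apply Lemmas \ref{lem:Y} and \ref{lem:decay} twice:
\[
u\in L^2_{-7/8}\ \Rightarrow\ f\in L^2_{9/8}\ \Rightarrow\ u,v\in L^2_{-3/8}\ \Rightarrow\ f\in L^2_{13/8}\ \Rightarrow\ u,v\in L^2_{1/8}.
\]
Thus $v\in L^2$ and $(h^{\rm c}-E)v=f$. It follows that $v=\widetilde ru$, and so $M(E)u=u-\beta v-f=0$. Since $E$ is not an eigenvalue of $H$, we conclude that $u=0$.

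\subsection*{Step 2: the limit}
Let
\[
\Omega=(1-\cG_+Y)^{-1},\qquad\Omega'=(1-Y\cG_+)^{-1},\qquad t=Y\Omega=\Omega'Y,\qquad S_0=1+2\pi i\,FtF^* .
\]
The operator $S_0-1$ is compact. From $\cG_+-\cG_+^*=2\pi iF^*F$ and the resolvent identity we obtain
\begin{equation}\label{eq:alg}
t-t^*=2\pi i\,t^*F^*Ft,\qquad\Omega F^*=\Omega'^*F^*S_0,\qquad\Im(\Omega\cG_+)=\pi\,\Omega'^*F^*F\Omega' .
\end{equation}
The first identity shows that $S_0$ is an isometry, hence unitary. Next,
\begin{equation}\label{eq:factor}
\begin{gathered}
1-\cG_{\mathbf w}Y=(1-2\pi iF^*QFt)(1-\cG_+Y),\\
1-2\pi iFtF^*Q=(1-S_0C\mathbf w)(1-C\mathbf w)^{-1}.
\end{gathered}
\end{equation}
The operator on the second line is invertible because $\|\mathbf w\|<1$. Hence $1-\cG_{\mathbf w}Y$ is invertible. Using $1+t\cG_+=\Omega'$, we find
\[
(1-\cG_{\mathbf w}Y)^{-1}\cG_{\mathbf w}=\Omega\cG_++2\pi i\,\Omega F^*\,C\mathbf w(1-S_0C\mathbf w)^{-1}F\Omega' .
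\]
By Lemma \ref{lem:Y} and \eqref{eq:Gw}, this is the norm limit of $M_L^{-1}=(1-\cG_LY_L)^{-1}\cG_L$. We insert it in \eqref{eq:krein} and define
\[
R_+=\widetilde R+T^*\Omega\cG_+T,\qquad D=CF\Omega'T,\qquad S=CS_0 .
\]
By \eqref{eq:alg}, we have $T^*\Omega F^*=D^*S$ and $\Im R_+=\pi D^*D$. Since $C\mathbf w(1-S_0C\mathbf w)^{-1}C^{-1}=\mathbf w(1-S\mathbf w)^{-1}$, this proves \eqref{eq:main}.

\subsection*{Step 3: an eigenvalue at $E$}
Let $H\Psi=E\Psi$, $u=\beta J^*\Psi$ and $v=\widetilde ru$. The equation $M(E)u=0$ reads
\[
u=Yu+\beta v,\qquad(h^{\rm c}-E)v=Yu .
\]
If $u\in L^2_a$ with $a\ge0$, Lemmas \ref{lem:Y} and \ref{lem:decay} give $u\in L^2_{a+1/2}$, with a corresponding bound. Since $\Psi=\widetilde RJu$, we get $\|\Psi\|_{H^1_a}\le C_a\|\Psi\|$ for every $a$. So $P$ has finite rank, and its range consists of rapidly decaying functions.

The operator $H'=H+P$ does not have the eigenvalue $E$. Put $H_L'=H_L+\chi_LP\chi_L$. Section \ref{sec:reduction} applies to $H_L'$, because the added term is nonnegative and maps every $L^2_a$ into every $L^2_{a'}$. Thus \eqref{eq:main} holds, without the pole, for the resolvent $R_L'$ of $H'_L$.

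For $\Psi$ in the range of $P$, the vectors $(H_L-E)\chi_L\Psi$ and $(H'_L-E-1)\chi_L\Psi$ are $O(L^{-\infty})$. Also $\Im z\ge cL^{-3/2}$ by Lemma \ref{lem:uniform}. Therefore
\[
R_L-R_L'=R_L\,\chi_LP\chi_L\,R'_L=\frac P{E-z}-\frac P{E+1-z}+O(L^{-\infty}),
\]
with no error term when $L=\infty$. We absorb $-P$ into $R_+$. The proof is complete. \qed

\subsection*{Interpretation of $S$}
Let $b\in\mathfrak a$ and $u=\Omega F^*b$. Then $u=F^*b+\cG_+f$ with $f=tF^*b$. As in Step 1, $M(E)u=0$, now in $L^2_{-s}$. Hence $\Psi=T^*u=D^*Sb$ solves $H\Psi=E\Psi$. (If $P\neq0$, it solves $H'\Psi=E\Psi$, which forces $P\Psi=0$.) Moreover $J^*\Psi=u/\sqrt\beta$. By the formula for the kernel of $G_+$, each partial wave of $J^*\Psi$ equals the corresponding component of
\[
(4\pi)^{-1/2}\big(u_l^-\,b-u_l^+\,Sb\big),
\]
up to $o(k^{-1/2})$ at infinity and a square integrable function. So $S$ maps incoming amplitudes to outgoing ones.

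\section{Rydberg series and the response function}\label{sec:conseq}

\begin{proof}[Proof of Theorem \ref{thm:rydberg}]
Let $E=\Sigma_1$ and $L=\infty$. Replacing $H$ by $H+P$ does not change the spectrum below $\Sigma_1$, so we may assume that $P=0$. By \eqref{eq:c0}, $C=1$. Hence $S=S_0$ and $S-1$ is compact.

For $E$ slightly above $\Sigma_1$ the same $J$ can be used. The operators $Y$ and $\cG_+$ are norm continuous in $E$. The operators $F$, $F^*$ and $C$ are strongly continuous, by the continuity of $\varphi_l$ and of $F^*F$. So $S$ is strongly continuous, which is the last assertion.

Put $z_n(\tau)=\Sigma_1-q^2/(4(n+\tau)^2)$. For $\Im\tau>0$, \eqref{eq:Gw} gives
\begin{equation}\label{eq:Gtau}
\cG(z_n(\tau))\to\cG_\tau=\cG_++2\pi i\,\frac{e^{2\pi i\tau}}{1-e^{2\pi i\tau}}F^*F .
\end{equation}
We extend this convergence to $\tau\in\C\setminus\Z$. Near $\Sigma_1$, the spectrum of $h^{\rm c}$ consists of $[\Sigma_1,\infty)$ and of the eigenvalues $z_n(0)$, which have multiplicity $2gn^2$. Let $\tau$ be in a compact subset of $\C\setminus\Z$, and set $z=z_n(\tau)$, $z'=z_n(i)$. The quantities $|z-z'|$, $\Im z'$ and ${\rm dist}(z,\sigma(h^{\rm c}))$ are all $O(n^{-3})$, and the last two are at least $cn^{-3}$. So for $\lambda\in\sigma(h^{\rm c})$,
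\[
\Big|\frac1{\lambda-z}-\frac1{\lambda-z'}\Big|\le C\,\Im\frac1{\lambda-z'} .
\]
By the spectral theorem, $\cG(z_n(\tau)):L^2_s\to L^2_{-s}$ is bounded locally uniformly in $\tau\in\C\setminus\Z$. By Vitali's theorem, \eqref{eq:Gtau} holds locally uniformly on this set.

Let $\Gamma$ be the boundary of the rectangle $(\tau_1,\tau_2)+i(-1,1)$, where $(\tau_1,\tau_2)=(-c,1-c)$ for item (1) and $(\tau_1,\tau_2)=(-c_2,-c_1)$ for item (2). A loop of invertible operators of the form identity plus compact has a winding number. It is defined as that of the determinant of a close finite-rank approximation, and it is invariant under homotopy.

By \eqref{eq:factor}, the loop $1-\cG_\tau Y$ is invertible on $\Gamma$ and has the same winding number as $(1-e^{2\pi i\tau}S)/(1-e^{2\pi i\tau})$. The latter is diagonal, with entries
\[
\frac{1-e^{2\pi i(\tau+\mu_j)}}{1-e^{2\pi i\tau}},
\]
which tend to $1$ uniformly on $\Gamma$ as $j\to\infty$. In case (1) each entry has as many zeros as poles inside $\Gamma$, so the winding number is $0$. In case (2) it is $\#\{j:c_1<\mu_j<c_2\}$. For large $n$, the loop $(1-\cG Y)(z_n(\tau))$ on $L^2_{-s}$ is invertible and has this same winding number.

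For fixed $n$, the operator $\cG Y$ is compact from $L^2_{-s}$ to $L^2$. Conjugating by $\jp x^a$ for $0\le a\le s$, we may therefore compute the winding number on $L^2$, where $1-\cG Y=\cG M$. We use the theorem of Gohberg and Sigal \cite{GohbergSigal}: for a finitely meromorphic Fredholm family that is invertible on $\Gamma$, the index $\frac1{2\pi i}{\rm tr}\oint_\Gamma A^{-1}dA$ is the number of zeros minus the number of poles inside $\Gamma$. This index is additive under products, and it is the winding number when $A-1$ is compact.

Here $\cG$ has no zeros, and its poles are the eigenvalues of $h^{\rm c}$, with their multiplicities. The family $M$ is holomorphic. By \eqref{eq:krein}, the poles of $M^{-1}$ are simple, so the multiplicity of a zero of $M$ is $\dim\ker M(z)=\dim\ker(H-z)$. The winding number is thus the number of eigenvalues of $H$ with $\nu-n\in(\tau_1,\tau_2)$, minus the same number for $h^{\rm c}$. The latter is $2gn^2$ in case (1) and $0$ in case (2).
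\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:laws}]
Take $L=\infty$ and let $\mathcal R(z)=\jp{\phi,(R(z)-P/(E-z))\phi}$. This is the Borel transform of $m_\phi$ with the atom at $E$ removed.

For $\Re z\ge E$ we have $\mathbf w=0$. By \eqref{eq:main}, the weighted norm of $R(z)-P/(E-z)$ is then bounded in a quarter-disc, and $\Im\mathcal R(z)\to\pi\|D\phi\|^2$ as $z\to E$. In particular there are no eigenvalues in some interval $(E,E+\varepsilon)$. Theorem \ref{thm:main}, applied at each point of that interval, shows that $\mathcal R$ extends continuously to it. This proves (1).

For (2), note that $\nu(\lambda_n+\Delta_n\tau-E)=n+\tau+O(1/n)$. Let $\Pi$ be the projection of $\mathfrak a$ on the components with $e_\alpha=E$, and $d=D\phi$. For $\Im\tau>0$, \eqref{eq:main} gives
\[
\mathcal R(\lambda_n+\Delta_n\tau)\to\Re\jp{\phi,R_+\phi}+i\pi\Big\langle d,\frac{1+e^{2\pi i\tau}S\Pi}{1-e^{2\pi i\tau}S\Pi}\,d\Big\rangle .
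\]
The left-hand side is the Borel transform of the rescaled measure, apart from the removed atom, which escapes to infinity. Pointwise convergence of Herglotz functions implies vague convergence of their measures. The limit is $1$-periodic, and its imaginary part tends to $\pi\|d\|^2$ as $\Im\tau\to\infty$. Its measure is therefore periodic, with mass $\|d\|^2$ per period.

If $E=\Sigma_1$, then $\Pi=1$, and the last term equals $-\pi\sum_j|\jp{b_j,d}|^2\cot\pi(\tau+\mu_j)$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:box}]
The cutoff ground states are quasimodes of $H_L$ with error $O(e^{-cL})$. By the min-max principle, each eigenvalue of $H_L$ lies above the corresponding one of $H$. Hence $E_{0,L}-E_0$ and $\psi_{0,L}-\psi_0$ are $O(e^{-cL})$. Since the box has radius $L$, the same holds in every $L^2_a$, with a smaller $c$.

As $\|R_L\|\le1/\Im z\le CL^{3/2}$, we may replace $(E_{0,L},\psi_{0,L})$ by $(E_0,\psi_0)$ in $\widehat K_L$, at the cost of an exponentially small error. The second term of \eqref{eq:K} involves the resolvent below the spectrum, and it converges. Applying Theorem \ref{thm:main} to the first term, both for $L$ and for $L=\infty$, gives the existence of $\widehat K(\omega)$ and \eqref{eq:box}.

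Let $z=\omega+i\eta$, and let $k$ be as in Section \ref{sec:coulomb}. We have $\Im k\ge\eta/(2|k|)$. This gives $-\log|w|\ge c\eta L$ in every channel. When $e_\alpha=E$, it also gives $-\log|w|\ge c\eta\min(L,1/\eta)^{3/2}$. So $\mathbf w\to0$ in the two stated regimes.

If $E=\Sigma_1$ and $\eta=\gamma L^{-3/2}$, then
\[
\int_0^L\sqrt{i\eta+q/r}\,dr=2\sqrt{qL}+\frac{i\gamma}{3\sqrt q}+O(L^{-1/2}),
\]
which gives \eqref{eq:crit}. As $L$ grows, $w_L$ goes around a circle infinitely many times. If \eqref{eq:crit} had a limit, the series $\sum_{n\ge1}w^n\jp{d,S^nd}$, with $d=D\phi_{\mathcal P}$, would be constant on that circle, so all its coefficients would vanish. The spectral measure of $S$ for $d$ would then be a multiple of Lebesgue measure. It is pure point, so $d=0$. Finally, $\Im\widehat K(\omega)=-\pi\|d\|^2$.
\end{proof}

\section{Appendix: weighted estimates for the Coulomb operator}

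This appendix uses only the definitions of Section \ref{sec:coulomb}.

\begin{lemma}\label{lem:compact}
Let $A_k\to A$ weakly on $L^2$. Suppose that $A_k$ and $A_k^*$ are uniformly bounded from $L^2$ to $H^1_a$ for some $a>0$. Then $A$ is compact and $A_k\to A$ in norm.
\end{lemma}

\begin{proof}
The embedding $H^1_a\subset L^2$ is compact. So there are finite-rank projections $Q$ for which $\|A_k-QA_kQ\|$ is arbitrarily small, uniformly in $k$.
\end{proof}

The next bound is of the type proved in \cite{FournaisSkibsted} for $L=\infty$ and $\zeta$ in a sector. We need it in a box, and down to the scale of the level spacing.

\begin{lemma}\label{lem:uniform}
Let $3/4<s\le1$ and $\delta,C_0>0$. There are $C,\eta_0>0$ such that, for all $\delta$-admissible pairs with $\zeta=\lambda+i\eta$, $|\zeta|\le C_0$ and $\eta\le\eta_0$,
\[
\eta\ge L^{-3/2}/C,\qquad\|G_L(\zeta)\|_{L^2_s\to H^1_{-s}}\le C .
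\]
\end{lemma}

\begin{proof}
In this proof $k=\sqrt{\lambda+q/r}$, and $\xi$ and $U$ are formed with $\lambda$ in place of $\zeta$.

\emph{A length scale.} We claim that there is $\ell\le L$ such that
\begin{equation}\label{eq:ell}
\lambda\ell\ge-q/10,\qquad\eta\ell=c\,k(\ell),
\end{equation}
with $c=c(\delta)>0$. Since $r/k(r)$ increases from $0$, it is enough to find $\ell$ with $\eta\ell\ge ck(\ell)$.
\begin{itemize}
\item If $L=\infty$ and $\lambda\ge0$, any large $\ell$ works.
\item If $L<\infty$ and $\lambda\ge-q/L$, take $\ell=L/10$. Then $\delta\le-\log|w|\le\eta\int_0^Lk^{-1}dr\le C\eta\ell/k(\ell)$.
\item If $\lambda<-q/L$, take $\ell=q/(10|\lambda|)$. Then $\delta\le2\pi\Im\nu\le C\eta|\lambda|^{-3/2}\le C\eta\ell/k(\ell)$.
\end{itemize}
It follows from \eqref{eq:ell} that $\ell^{-3/2}\le C\eta$. This proves the first assertion, and shows that $\ell$ is large. It also follows that $\eta\le Ck(\ell)^2$, so $k^2$ is comparable to $|\zeta|+q/r$ on $(0,\ell]$.

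\emph{Global bounds.} We work in one partial wave, with constants independent of $l$. Let $u$ solve
\[
-u''+\Big(\frac{l(l+1)}{r^2}-\frac qr-\zeta\Big)u=f,\qquad f\in C_c^\infty(0,L),
\]
with Dirichlet conditions, and put $\Theta=\int|f||u|$. Taking imaginary parts gives $\eta\|u\|^2\le\Theta$. The weight $m=(|\zeta|+q/r)^{-1}$ is concave and at most $1/\eta$. Multiplying the equation by $m\bar u$ and taking real parts therefore gives $\int m|u'|^2\le\|u\|^2+\Theta/\eta$.

On $(0,\ell]$, let $v=k^{1/2}u$ and $e=|v_\xi|^2+|v|^2$. Since $v_\xi=k^{-1/2}(u'+\frac{k'}{2k}u)$ and $|k'/k|\le C/r$, the two bounds imply
\begin{equation}\label{eq:global}
\eta\int_1^\ell k^{-1}e\,dr\le C\Theta .
\end{equation}

\emph{A monotone quantity.} We have $v_{\xi\xi}+(1-U)v=-k^{-3/2}(f+i\eta u)$. On $(0,\ell]$ we have $t\ge-1/10$ in \eqref{eq:U}, so both terms of $U$ are nonnegative. Their logarithmic derivatives, multiplied by $r$, are
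\[
-1-\frac t{1+t}\qquad\text{and}\qquad-\frac3{3+8t}-\frac{3t}{1+t},
\]
and both are at most $-1/2$. Let $\rho=r^a/(1+r^a)$ with $a=2s-3/2\in(0,1/2]$. Then $(\rho U)'\le0$, and hence
\[
\frac d{dr}\Big[\rho\big(e-U|v|^2\big)\Big]\ge\rho'e-2k^{-1/2}e^{1/2}|f|-\eta k^{-1}e .
\]
The bracket vanishes at $r=0$ and is at most $e$. We integrate over $(0,r_1)$ and average over $r_1\in[\ell/2,\ell]$. On that interval, $\rho'+1/\ell\le C\eta/k$ by \eqref{eq:ell}. We obtain
\[
\int_0^\ell\rho'e\le C\eta\int_0^\ell k^{-1}e+2\int_0^\ell k^{-1/2}e^{1/2}|f| .
\]
For small $\eta$, the part $r<1$ of the first integral on the right is absorbed by the left-hand side. The rest is controlled by \eqref{eq:global}. Since $k\rho'\ge c\jp r^{-2s}$, the Cauchy--Schwarz inequality gives
\[
\int_0^\ell\jp r^{-2s}|u|^2\le C\Theta+C\|f\|_{L^2_s}^2 .
\]
For $r\ge\ell$ we use $\jp r^{-2s}\le\ell^{-3/2}\le C\eta$ and $\eta\|u\|^2\le\Theta$. As $\Theta\le\|f\|_{L^2_s}\|u\|_{L^2_{-s}}$, we conclude that $\|u\|_{L^2_{-s}}\le C\|f\|_{L^2_s}$. We sum over partial waves, and the gradient is then estimated from the equation.
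\end{proof}

The last lemma rests on an identity of Kato \cite{Kato}.

\begin{lemma}\label{lem:decay}
Let $\lambda\ge0$, $a>-1/2$ and $f\in L^2_{a+3/2}$. Suppose that either
\begin{enumerate}
\item $v=G_+(\lambda)f$ and $\cF(\lambda)f=0$, or
\item $a>0$, $v\in H^2(\R^3)$ and $(h-\lambda)v=f$.
\end{enumerate}
Then $\||x|^av\|^2\le\dfrac1{q(4a+2)}\||x|^{a+3/2}f\|^2$.
\end{lemma}

\begin{proof}
We work in one partial wave. Consider the solution
\[
\frac i2\int_r^\infty\big(u_l^-(r)u_l^+(r')-u_l^+(r)u_l^-(r')\big)f(r')\,dr' .
\]
In case (1), $v$ equals this solution, because $\int\varphi_lf=0$. Using $k(r)/k(r')\le(r'/r)^{1/2}$ for $r'\ge r$, this solution satisfies
\begin{equation}\label{eq:tail}
k|v|+|v'|\le C_l\,r^{-1/4}\int_r^\infty r'^{1/4}|f|\,dr'=o(r^{-a-1}).
\end{equation}
If $a>0$, it is therefore square integrable at infinity. No nonzero combination of $u_l^\pm$ has this property, so $v$ equals this solution in case (2) as well.

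For $y=r^av$, the equation gives
\begin{multline*}
\frac d{dr}\Big[r^2|y'|^2+\big(\lambda r^2+qr+a(a+1)-l(l+1)\big)|y|^2\Big]\\
=(4a+2)r|y'|^2+(2\lambda r+q)|y|^2-2r^{a+2}\Re(\overline{y'}f)\ \ge\ q|y|^2-\frac{r^{2a+3}|f|^2}{4a+2}.
\end{multline*}
The bracket tends to $0$ at infinity by \eqref{eq:tail}. It also tends to $0$ along a sequence $r\to0$, since $v$ is $H^1$ near the origin and vanishes there. It remains to integrate and to sum over partial waves.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Agmon} S. Agmon, Spectral properties of Schrödinger operators and scattering theory, \emph{Ann. Scuola Norm. Sup. Pisa} 2 (1975).
\bibitem{BalslevCombes} E. Balslev and J.-M. Combes, Spectral properties of many-body Schrödinger operators with dilatation-analytic interactions, \emph{Comm. Math. Phys.} 22 (1971).
\bibitem{BGS} D. Bollé, F. Gesztesy and W. Schweiger, Scattering theory for long-range systems at threshold, \emph{J. Math. Phys.} 26 (1985).
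\bibitem{BBH} F. A. Bresciani, M. Bruno and M. T. Hansen, Finite-volume effects on smeared spectral densities, arXiv:2606.14349.
\bibitem{CHT} M. Colbrook, A. Horning and A. Townsend, Computing spectral measures of self-adjoint operators, \emph{SIAM Rev.} 63 (2021).
\bibitem{DerezinskiSkibsted} J. Dereziński and E. Skibsted, Quantum scattering at low energies, \emph{J. Funct. Anal.} 257 (2009).
\bibitem{DuchelLevitt} I. Duchemin and A. Levitt, Computing photoionization spectra in Gaussian basis sets, arXiv:2305.13736.
\bibitem{DLL} M.-S. Dupuy, E. Letournel and A. Levitt, Linear response and resonances in adiabatic time-dependent density functional theory, arXiv:2408.00009.
\bibitem{DupuyLevitt} M.-S. Dupuy and A. Levitt, Finite-size effects in response functions of molecular systems, arXiv:2102.09841.
\bibitem{FanoCooper} U. Fano and J. W. Cooper, Spectral distribution of atomic oscillator strengths, \emph{Rev. Mod. Phys.} 40 (1968).
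\bibitem{FournaisSkibsted} S. Fournais and E. Skibsted, Zero energy asymptotics of the resolvent for a class of slowly decaying potentials, \emph{Math. Z.} 248 (2004).
\bibitem{Gailitis} M. Gailitis, Behavior of cross sections near threshold of a new reaction in the case of a Coulomb attraction field, \emph{Soviet Phys. JETP} 17 (1963).
\bibitem{GohbergSigal} I. C. Gohberg and E. I. Sigal, An operator generalization of the logarithmic residue theorem and the theorem of Rouché, \emph{Math. USSR Sb.} 13 (1971).
\bibitem{InfeldHull} L. Infeld and T. E. Hull, The factorization method, \emph{Rev. Mod. Phys.} 23 (1951).
\bibitem{Ivrii} V. Ivrii, \emph{Microlocal Analysis, Sharp Spectral Asymptotics and Applications}, Springer, 2019.
\bibitem{Kato} T. Kato, Growth properties of solutions of the reduced wave equation with a variable coefficient, \emph{Comm. Pure Appl. Math.} 12 (1959).
\bibitem{Luscher} M. Lüscher, Two-particle states on a torus and their relation to the scattering matrix, \emph{Nucl. Phys. B} 354 (1991).
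\bibitem{MRT} V. A. Mandelshtam, T. R. Ravuri and H. S. Taylor, Calculation of the density of resonance states using the stabilization method, \emph{Phys. Rev. Lett.} 70 (1993).
\bibitem{DLMF} \emph{NIST Digital Library of Mathematical Functions}, Chapters 10 and 13.
\bibitem{PSS} P. Perry, I. M. Sigal and B. Simon, Spectral analysis of $N$-body Schrödinger operators, \emph{Ann. of Math.} 114 (1981).
\bibitem{RS4} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics IV: Analysis of Operators}, Academic Press, 1978.
\bibitem{Seaton} M. J. Seaton, Quantum defect theory, \emph{Rep. Prog. Phys.} 46 (1983).
\bibitem{SkibstedWang} E. Skibsted and X. P. Wang, \emph{Spectral Analysis of $N$-Body Schrödinger Operators at Two-Cluster Thresholds}, Springer, 2024.
\bibitem{Sussman} E. Sussman, Hydrogen-like Schrödinger operators at low energies, preprint, 2022.
\bibitem{Wigner} E. P. Wigner, On the behavior of cross sections near thresholds, \emph{Phys. Rev.} 73 (1948).
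\bibitem{Yafaev} D. R. Yafaev, The low energy scattering for slowly decreasing potentials, \emph{Comm. Math. Phys.} 85 (1982).
\bibitem{Zhislin} G. M. Zhislin, A study of the spectrum of the Schrödinger operator for a system of several particles, \emph{Trudy Moskov. Mat. Obshch.} 9 (1960).
\end{thebibliography}

\end{document}
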